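\documentclass[a4paper, 12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Thmint}{Theorem}
\renewcommand{\theThmint}{\Alph{Thmint}}
\newtheorem{Corint}[Thmint]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem*{Remint}{Remark}

\newcommand{\Cs}{C$^\ast$}
\newcommand{\IB}{\mathbb B}
\newcommand{\IC}{\mathbb C}
\newcommand{\IK}{\mathbb K}
\newcommand{\IM}{\mathbb M}
\newcommand{\IN}{\mathbb N}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ve}{\varepsilon}
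\newcommand{\id}{\mathrm{id}}
\newcommand{\KK}{\mathrm{KK}}
\DeclareMathOperator{\Ped}{Ped}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\mass}{mass}

\title[Amenable actions on the same simple AF-algebra]
{All countable groups act amenably on the same simple AF-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a simple AF-algebra with a tracial state on which every countable group acts amenably, and a stably finite simple nuclear \Cs-algebra on which every second countable locally compact group acts amenably. For each countable group, exact or not, we also determine which actions on the cone of traces and which equivariant Kasparov classes come from amenable actions on stably finite simple separable nuclear \Cs-algebras. The tools are superharmonic functions, equivariant Bratteli diagrams, and Toeplitz--Pimsner algebras.
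\end{abstract}
\maketitle

\section{Introduction}
An action of a discrete group $\Gamma$ on a \Cs-algebra $A$ is \emph{amenable} \cite{AD} when $A^{\ast\ast}$ is the range of an equivariant conditional expectation on $\ell^\infty(\Gamma)\mathbin{\bar\otimes}A^{\ast\ast}$, where $\Gamma$ acts diagonally. The theory for locally compact groups is developed in \cite{BEW}, \cite{OS}. Suzuki \cite{Suzeq} discovered that non-amenable groups can act amenably on simple \Cs-algebras. In the purely infinite case there is now a classification theorem \cite{GS}, and the range of its invariant is known: the equivariant Kasparov class of any amenable action on a separable nuclear \Cs-algebra occurs on a stable Kirchberg algebra (\cite{OS}; \cite{GS}, Theorem 3.13). In particular, the single algebra $\mathcal O_2\otimes\IK$ carries amenable actions of all second countable locally compact groups.

Less is known in the stably finite case. The main theorem of \cite{Suzsf} associates with each countable group a stably finite simple separable nuclear \Cs-algebra on which it acts amenably. The sequel \cite{SuzP} gives a general method based on Pimsner algebras. It yields stably projectionless examples and, for each countable group, an example on a simple AF-algebra (\cite{SuzP}, Theorem 8.6). In these constructions the algebra is built from the group. Bounded traces have been a further difficulty. Examples on unital stably finite simple \Cs-algebras, and on stably projectionless ones with a tracial state, were found only recently, for free groups \cite{SuzAF}.

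Our first theorem shows that one algebra serves all groups, and that it can have a tracial state. Here $\cW$ is the Razak--Jacelon algebra.

\begin{Thmint}\label{Thm:universal}
There is a simple separable AF-algebra $\cA$ with a tracial state which has the following properties.
\begin{enumerate}
\item Every countable group acts amenably on $\cA$.
\item Every second countable locally compact group acts amenably on $\cA\otimes\cW\otimes\IK$. It also acts amenably on a \Cs-algebra which is stably isomorphic to $\cA\otimes\cW$ and has a tracial state.
\end{enumerate}
\end{Thmint}

An algebra as in (1) must also have unbounded traces, and no AF-algebra works in (2); see Remark \ref{Rem:final}.

Our second theorem describes the range of the invariants. By a \emph{trace} we mean a densely defined lower semicontinuous tracial weight, and $T(A)$ denotes the cone of traces on $A$. A \emph{$\Gamma$-cone} is a cone $C$ over a non-empty metrizable Choquet simplex, with an action of $\Gamma$ by linear homeomorphisms. The action need not preserve any base. A \emph{scale} on $C$ is an invariant lower semicontinuous linear function $\Sigma\colon C\to[0,\infty]$ which vanishes only at $0$. If $A$ is a simple separable $\Gamma$-\Cs-algebra with a nonzero trace, then $T(A)$ is a $\Gamma$-cone and $\tau\mapsto\|\tau\|$ is a scale. We say that $A$ \emph{realizes} $(C,\Sigma)$ if $(T(A),\|\cdot\|)$ is equivariantly isomorphic to $(C,\Sigma)$. We call $C$ \emph{amenable} if the action on the space $\partial C$ of extreme rays is amenable in Zimmer's sense \cite{Zim} for every quasi-invariant probability measure.

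\begin{Thmint}\label{Thm:range}
Let $\Gamma$ be a countable group, and let $C$ be a $\Gamma$-cone with a scale $\Sigma$. The following are equivalent.
\begin{enumerate}
\item $C$ is amenable.
\item $(C,\Sigma)$ is realized by an amenable action on a simple separable \Cs-algebra.
\item $(C,\Sigma)$ is realized by an amenable action on a simple separable AF-algebra.
\item For every amenable action of $\Gamma$ on a separable nuclear \Cs-algebra $B$, the pair $(C,\Sigma)$ is realized by an amenable action on a simple separable nuclear $\cZ$-stable \Cs-algebra $A$ which is $\KK^\Gamma$-equivalent to $B$ and whose traces vanish on $K_0(A)$.
\end{enumerate}
\end{Thmint}

Thus the Kasparov class and the action on traces can be prescribed independently. The algebras in (4) are stably projectionless. Combined with the classification theorem of Gong and Lin, this reduces the existence of amenable actions on a given algebra of this type to a question about its traces.

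\begin{Corint}\label{Cor:lift}
Let $A$ be a stably finite simple separable nuclear $\cZ$-stable \Cs-algebra which satisfies the UCT and whose traces vanish on $K_0(A)$. An action of a countable group on the cone $T(A)$ is induced by an amenable action on $A$ if and only if it is amenable and preserves the norms of traces.
\end{Corint}

\begin{Remint}
(1): The necessity of amenability on traces goes back to \cite{AD79}; see also Remark 2.1 (3) of \cite{Suzsf} and, for unital algebras, \cite{GGKNV}. What is new is the converse. A given action may be amenable on traces without being amenable \cite{GKV}, so even for free groups it does not suffice to lift the generators.

\vspace{5pt}\noindent
(2): The algebras constructed here are non-unital. We prove Theorem \ref{Thm:range} only for discrete groups, and we leave open the analogue of Corollary \ref{Cor:lift} for a nonzero pairing of $K_0(A)$ with $T(A)$.
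\end{Remint}

For general background we refer to \cite{BO}, and for Choquet theory to \cite{Alf}.

\subsection*{Notations}
We include $0$ in $\IN$. The cone $T(A)$ has the topology of pointwise convergence on the Pedersen ideal $\Ped(A)$.

We write $\cQ$ for the universal UHF-algebra, $\cZ$ for the Jiang--Su algebra, and $\cZ_0$ for its stably projectionless analogue \cite{GL}. Each of $\cQ,\cZ,\cZ_0,\cW$ is simple and nuclear and has a unique trace up to scalars, which is bounded. Tensoring with them does not change the ideals or the traces, and we identify these accordingly. Groups act trivially on these four algebras. The algebras $\cZ$ and $\cZ_0$ are KK-equivalent to $\IC$, and $\cW$ is KK-equivalent to $0$.

Hilbert modules are countably generated, and left actions on correspondences are non-degenerate. For a Hilbert module $M$ over a $\Gamma$-\Cs-algebra and $g\in\Gamma$, let ${}^gM=\{g\xi:\xi\in M\}$ be the module with $(g\xi)(ga)=g(\xi a)$ and $\langle g\xi,g\eta\rangle=g\langle\xi,\eta\rangle$.

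A \emph{frame} of a Hilbert $R$-module $M$ is a sequence $(\xi_i)$ with $\sum_i\theta_{\xi_i,\xi_i}=1$ strictly. For $\tau\in T(R)$, the formula
\[\Tr_\tau(a):=\sum_i\tau(\langle\xi_i,a\xi_i\rangle)\]
defines a lower semicontinuous tracial weight on the algebra $\IB(M)$ of adjointable operators, independent of the frame. We call $d_M(\tau):=\Tr_\tau(1)$ the \emph{rank} of $M$. For an $R'$-$R$-correspondence $E$, we denote by $E^\ast\tau$ the pull-back of $\Tr_\tau$ to $R'$. This operation turns interior tensor products into compositions.

\section{Proofs}
We use the following known results.
\begin{enumerate}
\item[(F1)] Amenability holds for $C_0(G)$, and it is preserved by equivariant Morita equivalence, extensions, inductive limits, and tensoring with any nuclear $G$-\Cs-algebra \cite{BEW}, \cite{OS}.
\item[(F2)] Let $A$ be a simple separable nuclear $\cZ$-stable \Cs-algebra with the UCT, a nonzero trace, and a nonzero projection. If $K_1(A)=0$ and $K_0(A)$ is a $\IQ$-vector space which separates the traces, then $A$ is AF. Indeed, $K_0$ of a unital corner has the strict order given by the traces, and it has dense image in the affine functions on the trace simplex. So the corner has the Elliott invariant of an AF-algebra \cite{EHS}, and the classification theorem applies \cite{CGSTW}, \cite{GLN}.
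\item[(F3)] The algebras in Corollary \ref{Cor:lift} are classified by $(K_0,K_1,T,\|\cdot\|)$, and isomorphisms of this invariant are induced by isomorphisms of the algebras \cite{GL}, \cite{CE} (see also \cite{GLN}).
\item[(F4)] There are non-degenerate trace-preserving embeddings $\cZ_0\to\cW$ and $\cW\to\cZ_0$ \cite{Rob}, \cite{GL}.
\end{enumerate}

\subsection{Simple algebras from correspondences}
All our actions come from the next proposition. It is a variant of the construction in \cite{Kum}, \cite{Mey}, \cite{OS}. The description of traces follows Laca and Neshveyev \cite{LN}, and its use for producing stably finite amenable actions is due to Suzuki \cite{SuzP}.

Call a correspondence $E$ over $R$ \emph{minimal} if its left action is injective and no ideal $J\neq0,R$ satisfies $\langle E,JE\rangle\subset J$.

\begin{Prop}\label{Prop:Toeplitz}
Let $G$ be a second countable locally compact group, $R$ a separable nuclear amenable $G$-\Cs-algebra, and $E$ a minimal $G$-correspondence over $R$. Then there is a simple separable nuclear $\cZ$-stable amenable $G$-\Cs-algebra $A$ with a non-degenerate equivariant inclusion $R\subset A$ which is a $\KK^G$-equivalence. Restriction identifies $T(A)$ homeomorphically with a closed subcone of
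\[\{\tau\in T(R):E^\ast\tau\leq\tau\}.\]
This subcone contains $\sum_{n\geq0}(E^\ast)^n\sigma$ whenever $\sigma\in T(R)$ and the sum is densely defined.
\end{Prop}

For $t>0$ let $\cZ^{(t)}$ be a correspondence over $\cZ$ which multiplies the trace by $t$. To get one, take a Hilbert $\cZ$-module $M$ of rank $t$, and view $\cZ\otimes M$ as a module over $\cZ\otimes\cZ\cong\cZ$, with the left action on the first factor. Define $\cQ^{(t)}$ in the same way.

\begin{proof}
Replace $R$ by $R\otimes\cZ$, and replace $E$ by the direct sum of the correspondences $E\otimes\cZ^{(2^{-j})}$, $j\geq2$, each taken twice. This affects neither minimality nor $E^\ast$. Now $E$ has infinitely many summands, each with injective left action, and they come in isomorphic pairs. Let $\cT$ be the Toeplitz--Pimsner algebra of $E$, with creation operators $T_\xi$. We show that $A:=\cT\otimes\cZ$ works.

The algebra $\cT$ is nuclear (\cite{BO}, Section 4.6), and $R\subset\cT$ is a $\KK^G$-equivalence \cite{Pim}, \cite{Mey}. The fixed point algebra of the gauge action is an inductive limit of iterated extensions of the algebras $\IK(E^{\otimes n})$. It is amenable by (F1), hence so is $\cT$ by Theorem 5.1 of \cite{OS}.

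Let $\pi$ be a nonzero representation of $\cT$. By minimality it is faithful on $R$. The orthogonal complement of the ranges of finitely many summands of $E$ contains the range of another summand, so $R$ acts faithfully on this complement. By Theorem 3.1 of \cite{FR}, this condition implies that $\pi$ is faithful. Thus $\cT$ is simple.

Let $\varphi\in T(\cT)$ and $\tau:=\varphi|_R$. Extend $\varphi$ to a faithful normal semifinite trace on $\pi_\varphi(\cT)''$. For a non-empty word $w$ in the indices of the summands, let $E_w\subset E^{\otimes|w|}$ be the corresponding tensor product. Put $p_w:=\sum_iT_{\xi_i}T_{\xi_i}^\ast$ for a frame $(\xi_i)$ of $E_w$. These projections commute with $R$, they are orthogonal for distinct words of equal length, and
\[\varphi(ap_w)=(E_w^\ast\tau)(a),\quad a\in R_+.\]
Hence $E^\ast\tau\leq\tau$. As the summands come in pairs, we also get $\varphi(ap_w)\leq2^{-|w|}\tau(a)$. In particular $p_{w^n}$ decreases to $0$. For $\zeta\in E_w$ we have $p_wT_\zeta=T_\zeta$ and $T_\zeta p_{w^n}=p_{w^{n+1}}T_\zeta$. So if $T_\zeta$ is of trace class, then
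\[\varphi(T_\zeta)=\lim_n\varphi(p_{w^n}T_\zeta)=0.\]
Now let $a\in\Ped(R)_+$, $\xi\in E_w$, $\eta\in E_{w'}$, where we allow $E_\emptyset:=R$. Then $\varphi(aT_\xi T_\eta^\ast a)=\varphi(T_{a\eta}^\ast T_{a\xi})$. The trace class operator $T_{a\eta}^\ast T_{a\xi}$ either lies in $R$ or has the form $T_\zeta$ or $T_\zeta^\ast$ as above. Therefore $\tau$ determines the bounded functionals $\varphi(a\,\cdot\,a)$, and so it determines $\varphi$. Since $T(\cT)$ is zero or has a compact base, restriction is a homeomorphism onto a closed subcone.

Finally, the weight $\Tr_\sigma$ of the Fock module restricts to $\sum_n(E^\ast)^n\sigma$ on $R$. If it is densely defined on $R$, then it is densely defined on $\cT$ by non-degeneracy.
\end{proof}

\subsection{One algebra for all groups}
We choose $E$ so that the traces are the superharmonic measures of a kernel whose columns include all finitely supported rational measures. This hides the group from the Elliott invariant.

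\begin{proof}[Proof of Theorem \ref{Thm:universal}]
Let $G$ be a second countable locally compact group, and let $\Lambda\subset G$ be a countable dense subgroup.

\emph{Step 1: a weight on $\Lambda$.}
Take a probability measure $p$ on $\Lambda$ with full support, and put $q:=\sum_{n\geq1}n^{-2}p^{\ast n}$. Since $\sum_{k=1}^{n-1}k^{-2}(n-k)^{-2}\leq14n^{-2}$, we have $q\ast q\leq14q$. Choose a rational-valued function $\rho$ with $q/224\leq\rho\leq q/112$. Then $\rho\ast\rho\leq\rho/4$. Hence $\eta:=\sum_{n\geq1}(-1)^{n-1}\rho^{\ast n}$ satisfies
\begin{equation}\label{eq:eta}
\tfrac34\rho\leq\eta\leq\rho,\qquad\eta\ast\eta\leq\tfrac13\eta,\qquad(\delta_e+\rho)\ast\eta=\rho.
\end{equation}
In particular, $\eta\ast m$ is dominated by a multiple of $\eta$ whenever $m$ has finite support.

\emph{Step 2: the kernel.}
Put $V:=\Lambda\times\IN$. Let $(m_n)_{n\geq1}$ list the nonzero finitely supported functions $V\to\IQ_+$, each infinitely often, in such a way that $m_n$ is supported in $\Lambda\times\{0,\ldots,n-1\}$. Write $m_{n,i}:=m_n(\,\cdot\,,i)$. Choose $c_n\in(0,1/2)$ with $c_n\,\eta\ast m_{n,i}\leq2^{-n-1}\eta$ for all $i$. Next choose positive rationals $\ve_0=1,\ve_1,\ve_2,\ldots$ with
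\[\ve_n\leq c_n\ve_{n-1},\qquad\|\rho\|_1\sum_{n\geq0}\ve_n\in\IQ.\]
This is possible because $\sum_{n\geq1}\ve_n$ can be any number in $(0,c_1)$: take each $\ve_n$ just below what remains of that number. Define $m_0\colon V\to\IR_+$ by
\begin{equation}\label{eq:m0}
m_{0,i}:=\ve_i\eta-\sum_{n>i}\ve_n\,\eta\ast m_{n,i}\ \geq\ \tfrac12\ve_i\eta.
\end{equation}
For a measure $\nu=(\nu_n)_{n\in\IN}$ on $G\times\IN$, put
\[(F\nu)_i:=\sum_{n\geq0}\nu_n\ast m_{n,i},\qquad U\nu:=\sum_{k\geq0}F^k\nu.\]
Thus $F\delta_{(g,n)}=gm_n$, and both operators commute with left translations.

Let $\gamma:=(\ve_i\rho)_{i\in\IN}$. By \eqref{eq:eta} and \eqref{eq:m0}, we have $F(\delta_{(e,0)}+\gamma)=\gamma$. Hence $F\gamma=\gamma-m_0\leq\frac58\gamma$, and so $F^k\gamma\to0$. It follows that
\begin{equation}\label{eq:Green}
U\delta_{(e,0)}=\delta_{(e,0)}+\gamma,\qquad U\delta_{(e,n)}=\delta_{(e,n)}+Um_n.
\end{equation}
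By induction on $n$, each $U\delta_v$ with $v\in V$ is a strictly positive rational function on $V$ whose total mass is finite and rational.

\emph{Step 3: the algebra and its traces.}
Put $R:=C_0(G\times\IN)\otimes\cQ$, so that $T(R)$ is the cone of Radon measures on $G\times\IN$. Let $E$ be the direct sum of the modules
\[C_0(G\times\{n\})\otimes\cQ^{(m_n(s,i))},\qquad n\in\IN,\ (s,i)\in\supp m_n,\]
where $f\in C_0(G\times\IN)$ acts on the left as multiplication by $(g,n)\mapsto f(gs,i)$. This is a $G$-correspondence with $E^\ast=F$. Its left action is injective because $m_0$ has full support. If an ideal $J$ satisfies $\langle E,JE\rangle\subset J$, then the closed set on which $J$ vanishes contains, with any point $v$, the support of $U\delta_v$. This support is dense, so $E$ is minimal. Let $A_G$ be the algebra given by Proposition \ref{Prop:Toeplitz}. The norm of a trace on $A_G$ is the total mass of the corresponding measure. So the measures $U\delta_v$ give bounded traces.

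We claim that the $U\delta_v$, $v\in V$, generate $C:=\{\nu\in T(R):F\nu\leq\nu\}$ as a closed convex cone. Note first that an element $\nu\in C$ which is dominated by a finite measure of the form $U\sigma$ satisfies $F^k\nu\to0$, and hence $\nu=U(\nu-F\nu)$. For $\nu\in C$ and a compact set $Y$, this applies to $\nu\wedge U(\nu|_Y)$, which agrees with $\nu$ on $Y$. So the finite measures $U\sigma=\int U\delta_v\,d\sigma(v)$ are dense in $C$. Since $v\mapsto U\delta_v$ is continuous and $V$ is dense, the claim follows. Therefore $T(A_G)=C$.

The same observation shows that each $U\delta_v$ spans an extreme ray. If $m\colon V\to\IQ_+$ is nonzero and finitely supported, then by \eqref{eq:Green} we have $U\delta_{(e,n)}\to Um$ as $n\to\infty$ through the indices with $m_n=m$. Thus the extreme rays are dense, and $C$ is the cone over the Poulsen simplex, which is unique \cite{LOS}. By (F3), the KK-contractible algebra $A_G\otimes\cW\otimes\IK$ does not depend on $G$. This proves (2), with $\cA:=A_{\{e\}}$.

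\emph{Step 4: countable groups.}
Suppose now that $G=\Lambda$ is discrete. Then $A_G$ satisfies the UCT, $K_1(A_G)=0$, and $K_0(A_G)=\IQ V$, where $v\in V$ pairs with $h\in C$ as $h(v)$. By (F2), $A_G$ is AF. It remains to show that its scaled dimension group does not depend on $G$.

Put $\pi_v:=U\delta_v/\|U\delta_v\|_1$. Let $S\subset V$ be finite and non-empty. By the balayage principle, for each $h\in C$ there are unique numbers $b^S_v(h)\geq0$ with
\[\sum_{v\in S}b^S_v(h)\pi_v=h\quad\text{on }S,\]
and the left side is at most $h$ on all of $V$. (See \cite{KSK}, Chapter 8. To be in the setting there, replace $h$ by $h\wedge U(h|_S)$, and make $F$ substochastic by conjugating it with $\pi_{(e,0)}$.) By uniqueness, the rational matrix $(\pi_v(v'))_{v,v'\in S}$ is invertible. So the functions $b_v^S$ form a basis of $\IQ S\subset K_0(A_G)$. Nonzero elements of $C$ are strictly positive, so $(b^S_v)_{v\in S}$ maps $C\setminus\{0\}$ onto $\IR_+^S\setminus\{0\}$. Therefore a nonzero element of $\IQ S$ is positive in $K_0(A_G)$ exactly when all its coefficients in this basis are strictly positive.

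For $w\notin S$, call $y:=(b^S_v(\pi_w))_{v\in S}$ the \emph{type} of $w$ over $S$. It determines the change of basis:
\begin{equation}\label{eq:type}
b_v^S=b_v^{S\cup\{w\}}+y_v\,b_w^{S\cup\{w\}},\qquad v\in S.
\end{equation}
We claim that the types over $S$ are exactly the nonzero $y\in\IQ_+^S$ with $|y|:=\sum_vy_v<1$. The type of $w$ satisfies $\sum_vy_v\pi_v\leq\pi_w$, and equality fails, as one sees by applying $1-F$. Hence $|y|<1$. Conversely, given such a $y$, choose $n\geq1$ with $w:=(e,n)\notin S$ and
\[Um_n=(1-|y|)^{-1}\sum_{v\in S}y_v\pi_v.\]
Then \eqref{eq:Green} gives $\pi_w=(1-|y|)\delta_w+\sum_vy_v\pi_v$, so $w$ has type $y$.

Put $\Sigma_S:=\sum_{v\in S}b_v^S$. By \eqref{eq:type} these functions increase with $S$. Their limit is $\|\cdot\|_1$, because $\sum_{v\in S}h(v)\leq\Sigma_S(h)\leq\|h\|_1$. The projections $1_S\in R$ form an approximate unit of $A_G$. By compactness of a base of $C$, a positive class $k$ is therefore represented by a projection in $A_G$ if and only if $k<\|\cdot\|_1$ on $C\setminus\{0\}$, and this holds if and only if $k<\Sigma_S$ there for some $S$.

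Let $G'$ be another countable group, with vertex set $V'$. By the claim and a back-and-forth argument, we can enumerate $V=\{v_1,v_2,\ldots\}$ and $V'=\{v_1',v_2',\ldots\}$ so that for all $n\geq1$ the type of $v_{n+1}$ over $S_n:=\{v_1,\ldots,v_n\}$ equals that of $v'_{n+1}$ over $S_n':=\{v_1',\ldots,v_n'\}$. By \eqref{eq:type}, the maps $b^{S_n}_{v_i}\mapsto b^{S_n'}_{v_i'}$ combine to an isomorphism $K_0(A_G)\to K_0(A_{G'})$. By the descriptions above, it preserves the order and the scale. Elliott's classification of AF-algebras gives $A_G\cong A_{G'}$.
\end{proof}

\subsection{A Bratteli diagram for an amenable cone}
Until the proof of Theorem \ref{Thm:range}, fix a countable group $\Gamma$ and an amenable $\Gamma$-cone $C$. Let $L$ be the space of continuous linear functions $C\to\IR$, with the supremum norm over a fixed compact base $\Delta$. We write $f<f'$ for strict inequality on $C\setminus\{0\}$, and put $L_{++}:=\{f\in L:f>0\}$. Recall that $C$ is the positive cone of $L^\ast=C-C$. Each $x\in C$ is represented by a unique finite measure $\mu_x$ on the extreme boundary of $\Delta$, which we identify with $\partial C$.

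Every finite measure $\mu$ on $\partial C$ is absolutely continuous with respect to a quasi-invariant one. So amenability gives Reiter's condition (\cite{AD}, Th\'eor\`eme 3.3): for each finite $Q\subset\Gamma$ and $\delta>0$, there is a Borel map $m\colon\partial C\to\Prob(\Gamma)$, with all values supported in one finite set, such that
\begin{equation}\label{eq:Reiter}
\int\|g\,m(g^{-1}\xi)-m(\xi)\|_1\,d\mu(\xi)<\delta,\qquad g\in Q.
\end{equation}

A \emph{level} is a non-empty free $\Gamma$-set $V$ with finitely many orbits, together with an equivariant map $\psi\colon V\to L_{++}$. We extend $\psi$ linearly, and write $a_-$ for the coordinatewise negative part of $a\in\IQ V$. The next lemma is an approximate equivariant form of Shen's criterion \cite{EHS}. It is modelled on the presentation of amenable measured actions by matrix-valued random walks \cite{CW}, \cite{EG}.

\begin{Lem}\label{Lem:Shen}
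Let $(V,\psi)$ be a level, let $a\in\IZ V$ satisfy $\psi(a)\geq0$, and let $\ve>0$. Then there are a level $(V',\psi')$ and a positive equivariant homomorphism $P\colon\IZ V\to\IZ V'$ with $\psi'P=\psi$ and $\|\psi'((Pa)_-)\|<\ve$.
\end{Lem}
\begin{proof}
Let $v_1,\ldots,v_k$ represent the orbits of $V$. To a level $(V',\psi')$ and a positive equivariant linear map $P\colon\IQ V\to\IQ V'$, attach the vector
\[\bigl(\psi'((Pa)_-),\ \psi'Pv_1-\psi v_1,\ \ldots,\ \psi'Pv_k-\psi v_k\bigr)\in L^{k+1}.\]
These vectors form a convex set: take the disjoint union of two levels, and multiply the two maps $\psi'$ by $t$ and $1-t$. We claim that $0$ lies in its closure. By the Hahn--Banach theorem, it suffices to make all entries small at finitely many given points $x_1,\ldots,x_p\in C$. Put $x:=\sum_jx_j$.

Let $\cL\supset L$ be the vector lattice of positively homogeneous Borel functions on the union of the extreme rays which are bounded on the extreme boundary of $\Delta$. The group acts on $\cL$ by bounded lattice automorphisms. The formula $f(y):=\int f\,d\mu_y$ extends each $f\in\cL$ to a linear function on $C$. By the uniqueness of $\mu_y$, this defines a positive equivariant map $\cL\to L^{\ast\ast}$.

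Let $\Gamma$ act on $c_c(\Gamma,\cL)$ by translation of the variable only. For $m$ as in \eqref{eq:Reiter} with $\mu=\mu_x$, put $m_h(\xi):=m(\xi)(h)$. Define positive maps
\begin{align*}
\Psi&\colon c_c(\Gamma,\cL)\to\cL,&\Psi(b)&:=\sum_hh\,b(h),\\
\phi&\colon L\to c_c(\Gamma,\cL),&\phi(f)(h)&:=h^{-1}(m_hf).
\end{align*}
Then $\Psi$ is equivariant, $\Psi\phi=\id$, and
\begin{equation}\label{eq:defect}
\Psi(|g\phi(f)-\phi(gf)|)(\xi)=\|g\,m(g^{-1}\xi)-m(\xi)\|_1\,|gf|(\xi).
\end{equation}
Define a positive equivariant map $P_0$ on $\IQ V$ by $P_0(gv_i):=g\phi(\psi v_i)$. Then $\Psi P_0=\psi$. Since $\phi(\psi a)\geq0$, we have $(P_0a)_-\leq|P_0a-\phi(\psi a)|$. By \eqref{eq:Reiter} and \eqref{eq:defect}, we can choose $m$ so that $\Psi((P_0a)_-)(x)$ is as small as we like.

Only finitely many of the functions $P_0(v_i)(h)$ are nonzero. Approximate them in norm by non-negative rational combinations of $\chi_1,\ldots,\chi_l\in\cL$, the homogeneous extensions of the indicator functions of a Borel partition of the extreme boundary. This perturbs $P_0$ to a positive equivariant map $P\colon\IQ V\to\IQ V'$, where
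\[V':=\{\delta_h\otimes\chi_j:h\in\Gamma,\ 1\leq j\leq l\}.\]
The inclusion $\IQ V'\subset c_c(\Gamma,\cL)$ preserves negative parts. For a close enough approximation, $\Psi((Pa)_-)$ and all $\Psi Pv_i-\psi v_i$ are small at $x_1,\ldots,x_p$. These conditions involve the values of the $\chi_j$ at only finitely many points of $C$. By the bipolar theorem, $L_{++}$ is weak-$\ast$ dense in the positive cone of $L^{\ast\ast}$. So the conditions remain true with $\Psi$ replaced by $\psi'(\delta_h\otimes\chi_j):=hf_j$, for suitable $f_j\in L_{++}$. This proves the claim.

Let $t>0$ be small. By the claim, we can arrange that $\|\psi'((Pa)_-)\|<\ve/2$ and $(1-t)\psi v_i<\psi'Pv_i<(1+t)\psi v_i$. After dividing $\psi'$ by $1+t$, the remainder $r:=\psi-\psi'P$ satisfies $0<r(v)<2t\psi(v)$ for $v\in V$. Adjoin the level $(V,r)$ to $(V',\psi')$, and replace $P$ by $(P,\id)$. Now $\psi'P=\psi$, and $\psi'((Pa)_-)$ has grown by at most $2t\psi(a_-)$. Finally, replace $(P,\psi')$ by $(NP,\psi'/N)$ to clear denominators.
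\end{proof}

We now build levels $(V_n,\psi_n)$ and positive equivariant maps $P_n\colon\IZ V_n\to\IZ V_{n+1}$ with $\psi_{n+1}P_n=\psi_n$. We interleave three kinds of steps.
\begin{itemize}
\item Apply Lemma \ref{Lem:Shen} to the image of an element $a\in\IZ V_j$ with $\psi_j(a)\geq0$, with $\ve=1/l$. Every choice of $(j,a,l)$ is to be treated eventually.
\item Multiply by $l$ and divide $\psi_n$ by $l$. Every $l\geq1$ is to occur infinitely often.
\item Split each orbit representative $v$ into two vertices, with values $f/N$ and $\psi_n(v)-f/N$ for a large $N$. Here $f$ runs through a countable dense subset of $L_{++}$.
\end{itemize}
At each step we discard the orbits of $V_{n+1}$ which meet the support of no $P_nv$. The ordered group $K:=\varinjlim\IZ V_n$ is a $\IQ$-vector space. The induced equivariant map $\psi\colon K\to L$ has the following properties.
\begin{enumerate}
\item[(D1)] $\psi(K_+\setminus\{0\})$ is a dense subset of $L_{++}$.
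\item[(D2)] If $\psi(k)\geq0$ and $\ve>0$, then $k+r\geq0$ for some $r\in K_+$ with $\|\psi(r)\|<\ve$.
\end{enumerate}

Let $D=\varinjlim D_n$ be the AF-algebra of this Bratteli diagram, with $D_0=c_0(V_0)$ and non-degenerate connecting maps. So $D_n$ is a $c_0$-sum of matrix algebras indexed by $V_n$, which $\Gamma$ permutes freely. We define the connecting maps at orbit representatives of $V_{n+1}$ and extend them equivariantly. By (F1), $D$ is an amenable $\Gamma$-\Cs-algebra. We have $K_0(D)=K$, and $T(D)$ is the cone of positive homomorphisms $K\to\IR$. Through $\psi$ we regard $C$ as a subcone of $T(D)$. For $v\in V_n$, let $e_v\in D_n$ be a minimal projection in the summand $v$.

In general $T(D)$ is larger than $C$. We remove the extra traces with modules whose rank is infinite outside $C$. For $k\in K_+$, let $[k]$ be the finitely generated projective Hilbert $D$-module of class $k$. As $D$ is AF, every Hilbert $D$-module has the form $\bigoplus_j[k_j]$. It is determined up to isomorphism by its \emph{interval}
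\[\{k\in K_+:k\leq k_1+\cdots+k_n\text{ for some }n\}.\]
The intervals that occur are the non-empty hereditary upward directed subsets of $K_+$. The rank of the module at $h\in T(D)$ is the supremum of $h$ over the interval.

\begin{Lem}\label{Lem:modules}
Let $f\colon C\to[0,\infty]$ be lower semicontinuous and linear, with $f>0$. Then $\cI_f:=\{k\in K_+:\psi(k)<f\}$ is the interval of a full Hilbert $D$-module $M_f$ whose rank on $C$ is $f$. Moreover:
\begin{enumerate}
\item ${}^gM_f\cong M_{gf}$ for $g\in\Gamma$.
\item $M_f\oplus Y\cong M_{f+f'}$ for every Hilbert $D$-module $Y$ with rank $f'$ on $C$.
\item $d_{M_f}(h)=\infty$ for $h\in T(D)\setminus C$.
\end{enumerate}
\end{Lem}
\begin{proof}
The set $\{f'\in L:f'<f\}$ is open and upward directed, with supremum $f$ (\cite{Alf}, Section I.1). By (D1), $\psi(\cI_f)$ is cofinal in it. Given $k_1,k_2\in\cI_f$, take $k\in\cI_f$ with $\psi(k)\geq\psi(k_1),\psi(k_2)$. By (D2), adding two small positive elements to $k$ gives an upper bound of $k_1,k_2$ in $\cI_f$. So $\cI_f$ is an interval, of rank $f$ on $C$. It contains a positive multiple of every element of $K_+$, so $M_f$ is full. Assertion (1) is clear.

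For (2), the interval of $M_f\oplus Y$ is clearly contained in $\cI_{f+f'}$. Conversely, let $k\in\cI_{f+f'}$. By compactness of $\Delta$, there are $k_1\in\cI_f$ and $k_2$ in the interval of $Y$ with $\psi(k)\leq\psi(k_1+k_2)$. By (D2), $k\leq(k_1+r)+k_2$ with $k_1+r\in\cI_f$.

For (3), suppose that $h$ is bounded on $\cI_f$. By rational scaling, there is a constant $c$ with $h(r)\leq c\|\psi(r)\|$ for all $r\in K_+$. By (D2), $\psi(k)\geq0$ then implies $h(k)\geq0$. So $h$ factors through a positive functional on $\psi(K)$. By (D1) this extends to a positive functional on $L$, that is, $h\in C$.
\end{proof}

\begin{Lem}\label{Lem:corr}
Let $R$ be a separable $\Gamma$-\Cs-algebra. Let $(N_f)_{f\in L_{++}}$ be Hilbert $R$-modules with $N_f\oplus N_{f'}\cong N_{f+f'}$ and ${}^gN_f\cong N_{gf}$. Then there is an equivariant $D$-$R$-correspondence $E$ with $e_vE\cong N_{\psi(v)/2}$ for all vertices $v$.
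\end{Lem}
\begin{proof}
Since $\Gamma$ acts freely on $V_n$, an equivariant $D_n$-$R$-correspondence $E_n$ is determined up to equivariant unitary equivalence by the modules $e_vE_n$ at orbit representatives $v$, and these can be prescribed freely. Take $e_vE_n=N_{\psi(v)/2}$ at the representatives. Then the same holds up to isomorphism for all $v\in V_n$. By additivity and $\psi_{n+1}P_n=\psi_n$, the restriction of $E_{n+1}$ to $D_n$ is equivalent to $E_n$. Identifying the $E_n$ along these equivalences, we get compatible left actions of all the $D_n$ on one equivariant module.
\end{proof}

\subsection{Equivariant modules of prescribed rank}
The next lemma will produce the scale. Its proof is by cutting and stacking, in the spirit of \cite{OW}. Overlaps between tiles are resolved by a random ordering, a device known from \cite{CKR}.

\begin{Lem}\label{Lem:scale}
Every $\Gamma$-invariant interval $\cI\subset K_+$ is the interval of an equivariant Hilbert $D$-module.
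\end{Lem}
\begin{proof}
A \emph{castle} $\cC=(F_i,k_i)_i$ is a finite family of pairs, where $F_i\subset\Gamma$ is finite and non-empty and $k_i\in K_+$. Put
\[\mass(\cC):=\sum_i\sum_{g\in F_i}gk_i,\qquad Q\cC:=(QF_i,k_i)_i.\]
Here and below, $Q$ and $Q'$ are finite subsets of $\Gamma$ containing $e$. A \emph{$Q$-embedding} of $\cC$ into $\cC'=(F_j',k_j')_j$ is a family of finite sets $T_{ij}\subset\Gamma$ with the following properties.
\begin{itemize}
\item $k_i=\sum_j\sum_{t\in T_{ij}}tk_j'$ for each $i$.
\item For each $j$, the sets $F_it$ indexed by the pairs $(i,t)$ with $t\in T_{ij}$ are pairwise disjoint, and $QF_it\subset F_j'$.
\end{itemize}
Call $\cC$ \emph{$Q$-good} if it has a $Q$-embedding into a castle $\cC'$ with
\[\mass(S\cC')\in\cI,\qquad\text{where }S:=\{e\}\cup\bigcup_i(QF_i)(QF_i)^{-1}.\]

\emph{Claim.} If $\cC$ is $Q$-good, then for any $Q'$ and any $k\in\cI$, it has a $Q$-embedding into a $Q'$-good castle $\cC''$ with $k\leq\mass(\cC'')\in\cI$.

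Take $\cC'$, $T_{ij}$ and $S$ as above, and put $S':=Q'(\{e\}\cup\bigcup_jF_j'F_j'^{-1})Q'^{-1}$. As $\cI$ is directed and invariant, there are $\sigma,\sigma'\in\cI$ with
\[\sigma\geq k,\qquad\sigma\geq\mass(S\cC'),\qquad\sigma'\geq g\sigma\quad(g\in S'Q').\]
Choose $n$ so that $\sigma$, $\sigma'$ and the $k_j'$ are represented in $\IZ_+V_n$, with the second and third inequalities valid there.

Fix an orbit representative $v\in V_n$, and let $\sigma_v(g)$ be the coefficient of $gv$ in $\sigma$. For each $j$ and $s\in\Gamma$, take as many copies of the set $F_j's$ as the coefficient of $sv$ in $k_j'$. We call these finitely many copies \emph{tiles}. For $Z\subset\Gamma$, let $N(Z)$ be the number of tiles meeting $Z$. The coefficient of $gv$ in $\mass(S\cC')$ is $N(Sg)$. If $Z$ is a right translate of some $QF_i$, then $Z\subset Sg$ for all $g\in Z$. Hence
\begin{equation}\label{eq:height}
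\sigma_v\geq N(Z)\quad\text{on }Z.
\end{equation}

Let $\Omega_v$ be the set of linear orders on the tiles. For each integer $1\leq y\leq\max\sigma_v$, put $H_y:=\{g:\sigma_v(g)\geq y\}$. Each $\omega\in\Omega_v$ partitions $H_y$ into \emph{cells} as follows. The cell of a tile consists of the points of $H_y$ for which it is the first tile containing them. Each point of $H_y$ that lies in no tile is a cell by itself.

Let $\cC''$ consist of the pairs $(F,v/|\Omega_v|)$, one for each $(v,\omega,y)$ and each non-empty cell $F$. Let $\cC'''$ consist of the pairs $(Q'H_y,v/|\Omega_v|)$, one for each $(v,\omega,y)$. Then $\mass(\cC'')=\sigma$, and the partitions define a $Q'$-embedding of $\cC''$ into $\cC'''$. Every cell $F$ satisfies $(Q'F)(Q'F)^{-1}\subset S'$. The coefficient of $gv$ in $\mass(S'\cC''')$ is $\max_{h\in S'Q'}\sigma_v(h^{-1}g)$, so this mass is at most $\sigma'$. Thus $\cC''$ is $Q'$-good.

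It remains to embed $\cC$ into $\cC''$. Consider a tile $F_j's$, an index $i$, and $t\in T_{ij}$. Put $Z:=QF_its\subset F_j's$. Select the pairs $(\omega,y)$ for which $y\leq N(Z)$ and this tile is the first among the $N(Z)$ tiles meeting $Z$. Their number is
\[\frac{|\Omega_v|}{N(Z)}\cdot N(Z)=|\Omega_v|.\]
For each of them, $Z$ lies in the cell of this tile by \eqref{eq:height}, and we place $F_its$ in that cell. The sets placed in one cell are disjoint, because they come from one tile. The sum of the elements $tsv/|\Omega_v|$ over all placements of $F_i$, for all $v$, is $\sum_j\sum_{t\in T_{ij}}tk_j'=k_i$. This proves the claim.

Let $Q_n$ increase to $\Gamma$. The empty castle is $Q_0$-good. So the claim gives castles $\cC_n$, with $Q_n$-embeddings into $\cC_{n+1}$, whose masses are cofinal in $\cI$. For $\cC_n=(F_i,k_i)_i$, form the algebraic direct sums
\[Y_n:=\bigoplus_i\bigoplus_{g\in F_i}{}^g[k_i]\ \subset\ \widetilde Y_n:=\bigoplus_i\bigoplus_{g\in\Gamma}{}^g[k_i].\]
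The second is an equivariant pre-Hilbert module. Write $\cC_{n+1}=(F_j',k_j')_j$ and choose unitaries $[k_i]\cong\bigoplus_j\bigoplus_{t\in T_{ij}}{}^t[k_j']$. They extend to an equivariant module map $\widetilde Y_n\to\widetilde Y_{n+1}$. This map is isometric on $Y_n$ by disjointness, and it sends $Q_nY_n$ into $Y_{n+1}$. Hence $\bigcup_nY_n$ is a $\Gamma$-invariant submodule of the algebraic limit of the $\widetilde Y_n$. Its inner product is equivariant, since for $\xi,\eta\in Y_n$ and $g\in Q_n$ both $\langle\xi,\eta\rangle$ and $\langle g\xi,g\eta\rangle$ can be computed in $\widetilde Y_{n+1}$. Its completion has interval $\cI$.
\end{proof}

\subsection{The range of the invariants}
To prescribe the Kasparov class, we present it as a quotient of an algebra with enough traces. The argument is an equivariant version of Voiculescu's proof \cite{Voi} that suspensions are quasidiagonal.

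\begin{Lem}\label{Lem:QD}
Let $B$ be a separable $\Gamma$-\Cs-algebra. Put
\[B_1:=C_0(0,1)\otimes B,\qquad B_2:=C_0(0,1)\otimes\IK(\ell^2\Gamma)\otimes B_1,\]
where $\Gamma$ acts on $\IK(\ell^2\Gamma)$ through the left regular representation. Then there are integers $d_n$ and an equivariant completely positive contraction
\[\Phi\colon B_2\to\prod_{n\geq1}c_0(\Gamma,\IM_{d_n})\]
which is an injective $\ast$-homomorphism modulo $\bigoplus_nc_0(\Gamma,\IM_{d_n})$.
\end{Lem}
\begin{proof}
Fix a proper length function $|\cdot|$ on $\Gamma$ and a dense sequence $(t_n)$ in $(0,1)$. Put $h_n(s):=t_n-|s|/n^2$. Let $\eta_n(s)\in L^2(\IR)$ be the normalized indicator function of $[h_n(s)-1/n,h_n(s)]$. We extend functions in $C_0(0,1)$ by zero. Compression by the isometry $\delta_s\mapsto\eta_n(s)\otimes\delta_s$ is a completely positive contraction $\chi_n$ on $C_0(0,1)\otimes\IK(\ell^2\Gamma)$, with
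\[\chi_n(f\otimes e_{s,t})=\langle\eta_n(s),f\eta_n(t)\rangle e_{s,t}.\]
This vanishes unless $|s|,|t|<n^2$, so $\chi_n$ takes values in a matrix algebra. We have $\|\eta_n(gs)-\eta_n(g)\|^2\leq2|s|/n$ for all $g$. Since $f$ is uniformly continuous, it follows that
\begin{equation}\label{eq:chi}
\lim_n\,\sup_{g\in\Gamma}\|\chi_n(f\otimes e_{gs,gt})-f(h_n(g))e_{gs,gt}\|=0.
\end{equation}

Let $(b_i)$ be dense in $B_1$. As $B_1$ is quasidiagonal \cite{Voi}, there are completely positive contractions $\phi_n$ from $B_1$ to matrix algebras which are multiplicative and isometric up to $1/n$ on $\{gb_i:i\leq n,\ |g|\leq n^2\}$. Put
\[\Phi(b)_n(g):=(\chi_n\otimes\phi_n)(g^{-1}b).\]
The map $\Phi$ is equivariant. On an element $f\otimes e_{s,t}\otimes b_i$, each of its coordinates has finite support in $g$. By \eqref{eq:chi}, and because $f(h_n(g))=0$ for $|g|\geq n^2$, the coordinates are asymptotically multiplicative on such elements, uniformly in $g$. So $\Phi$ is a $\ast$-homomorphism modulo the direct sum. Its value on $f\otimes e_{e,e}\otimes b$ has norm at least $\limsup_n|f(t_n)|\,\|\phi_n(b)\|=\|f\|\|b\|$. Every nonzero ideal of $B_2$ contains a nonzero element of this form, so the homomorphism is injective.
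\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:range}]
Clearly (3) implies (2). So does (4), by taking $B=c_0(\Gamma)$.

(2)$\Rightarrow$(1): Let $A$ realize $(C,\Sigma)$. Let $\mu$ be a quasi-invariant probability measure on $\partial C$, and let $\tau\in T(A)$ be its barycenter. For each $g$, the measure representing $g\tau$ is equivalent to $\mu$. So $\pi_\tau(A)''$ is an invariant direct summand of $A^{\ast\ast}$. The central decomposition of $\tau$ identifies its center equivariantly with $L^\infty(\partial C,\mu)$. The expectation that witnesses amenability therefore restricts to an equivariant conditional expectation $\ell^\infty(\Gamma)\mathbin{\bar\otimes}L^\infty(\partial C,\mu)\to L^\infty(\partial C,\mu)$. This is Zimmer's amenability.

For the remaining implications assume (1), and keep the notation of the previous subsections. By Lemmas \ref{Lem:modules} and \ref{Lem:scale}, there is an equivariant Hilbert $D$-module $Y$ with interval $\cI_\Sigma$. Its rank on $C$ is $\Sigma$.

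(1)$\Rightarrow$(3): Apply Lemma \ref{Lem:corr} to the modules $M_f$, to get a correspondence $E$ over $D$. Every nonzero ideal of $D$ contains some $e_v$, and $e_vE$ is full. So $E$ is minimal. If $h\in T(D)$ satisfies $E^\ast h\leq h$, then $e_vE$ has finite rank at $h$, and $h\in C$ by Lemma \ref{Lem:modules} (3). For $x\in C$ we have $E^\ast x=x/2$, so $x=\sum_n(E^\ast)^n(x/2)$. Hence the algebra $A_1$ given by Proposition \ref{Prop:Toeplitz} has $T(A_1)=C$. It is AF by (D1) and (F2). The algebra $\IK(Y\otimes_DA_1)$ is equivariantly Morita equivalent to $A_1$, and its trace $\Tr_x$ has norm $d_Y(x)=\Sigma(x)$. This proves (3).

(1)$\Rightarrow$(4): We carry out the same construction over an extension of $B_2$.

\emph{Step 1: the extension.}
Take $B_2$ and $\Phi$ from Lemma \ref{Lem:QD}. The algebra $B_2$ is nuclear, amenable, and $\KK^\Gamma$-equivalent to $B$. Put $J:=\bigoplus_nc_0(\Gamma,\IM_{d_n})$ and $B':=\Phi(B_2)+J$, so that $B'/J=B_2$. Let $b\in B'$ be strictly positive. Let $\cB$ be the countable set of all translates of the elements $(b-1/l)_+$, $l\geq1$. For $c\in\cB$, each coordinate $c_n\in c_0(\Gamma,\IM_{d_n})$ has finite support.

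For nonzero $k_n\in K_+$, consider the equivariant Hilbert $D$-module
\[X:=D\oplus\bigoplus_{n\geq1}\bigoplus_{g\in\Gamma}\IC^{d_n}\otimes{}^g[k_n].\]
Let $B'$ act diagonally on $X$, as zero on the first summand. For $c\in\cB$, the module $c_nX$ is finitely generated and projective, and its rank on $C$ is
\[r_{c,n}:=\sum_g\operatorname{rank}(c_n(g))\,g\psi(k_n)\in L.\]
As $\cB$ is countable, we can choose the $k_n$ so small that
\begin{equation}\label{eq:summable}
\sum_n\|r_{c,n}\|<\infty\quad\text{for all }c\in\cB.
\end{equation}
Put $I:=\IK(X)$ and $R_0:=B'+I\subset\IB(X)$. Since $B'\cap I=J$, we have $R_0/I=B_2$. The set $\cB\cup I$ generates $R_0$ as a closed ideal. So by \eqref{eq:summable}, $\tau_x:=X^\ast x$ is a trace on $R_0$ for every $x\in C$.

The first summand of $X$ makes $D$ a full corner of $I$, and $\tau_x|_D=x$. We regard Hilbert $D$-modules as Hilbert $R_0$-modules by applying $\,\cdot\otimes_DR_0$. In this way $c_nX$ becomes $c_nR_0$.

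\emph{Step 2: modules which single out the traces $\tau_x$.}
For $c\in\cB$ and $j\in\IN$, put $c_{>j}:=c-c_1-\cdots-c_j$. Then
\begin{equation}\label{eq:peel}
\overline{c_{>j}R_0}=c_{j+1}R_0\oplus\overline{c_{>j+1}R_0},
\end{equation}
and $\overline{c_{>j}R_0}$ has rank $\sum_{n>j}r_{c,n}(x)$ at $\tau_x$. For a function $j\colon\cB\times\IN\to\IN$, put
\[N(j):=\bigoplus_{(c,l)}\overline{c_{>j(c,l)}R_0},\qquad r(j):=\sum_{(c,l)}\ \sum_{n>j(c,l)}r_{c,n}.\]
Given $f\in L_{++}$, use \eqref{eq:summable} to choose $j$ so that the last series converges absolutely in $L$ and $r(j)<f$. Define
\[N_f:=N(j)\oplus M_{f-r(j)}.\]
This Hilbert $R_0$-module is full and has rank $f(x)$ at $\tau_x$. If $j'\geq j$, then by \eqref{eq:peel}, $N(j)$ is the direct sum of $N(j')$ and a $D$-module of rank $r(j)-r(j')$ on $C$. Any two choices of $j$ have a common upper bound, so Lemma \ref{Lem:modules} (2) shows that the isomorphism class of $N_f$ is independent of $j$. Using the invariance of $\cB$ and a bijection $\IN\sqcup\IN\to\IN$, we conclude that ${}^gN_f\cong N_{gf}$ and $N_f\oplus N_{f'}\cong N_{f+f'}$.

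Suppose that $N_f$ has finite rank at $\tau\in T(R_0)$. We show that $\tau=\tau_x$ for some $x\in C$. By Lemma \ref{Lem:modules} (3), $x:=\tau|_D$ lies in $C$. So $\tau$ and $\tau_x$ agree on $I$. For $a\in(R_0)_+$ and a frame $(\xi_i)$ of $X$, we get
\[\tau_x(a)=\sum_i\tau(a^{1/2}\theta_{\xi_i,\xi_i}a^{1/2})\leq\tau(a).\]
Each $c\in\cB$ contributes infinitely many summands to $N(j)$, so $\inf_n\tau(c_{>n})=0$. Hence $\tau(c)=\sum_n\tau(c_n)=\tau_x(c)$. The positive tracial functional $\tau-\tau_x$ on $\Ped(R_0)$ thus vanishes on $\cB\cup\Ped(I)$. It therefore vanishes on the algebraic ideal generated by this set, which is dense and so equals $\Ped(R_0)$. Thus $\tau=\tau_x$.

Apply Lemma \ref{Lem:corr} to the $N_f$ to get a $D$-$R_0$-correspondence $E$. Put $E_0:=X\otimes_DE$. This is an equivariant correspondence over $R_0$ with injective left action, and
\begin{equation}\label{eq:E0}
e_vE_0\cong N_{\psi(v)/2},\qquad E_0^\ast\tau_x=X^\ast(x/2)=\tau_x/2.
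\end{equation}

\emph{Step 3: removing the Kasparov class of $I$.}
By (F4), regard $\cZ_0$ as a non-degenerate subalgebra of $\cW$, and put
\[R:=R_0\otimes\cZ_0+I\otimes\cW\ \subset\ R_0\otimes\cW.\]
This is an extension of $B_2\otimes\cZ_0$ by $I\otimes\cW$, so it is nuclear and amenable. The extension has the equivariant completely positive contractive section $\Phi\otimes\id$, and its ideal is $\KK^\Gamma$-contractible. Hence $R$ is $\KK^\Gamma$-equivalent to $B$ (\cite{MN}, Section 2).

The restriction maps $T(R_0\otimes\cW)\to T(R)\to T(R_0\otimes\cZ_0)$ have a bijective composite. The second map is injective, because a trace on $R$ is determined by its restrictions to the two summands, and a trace on $I\otimes\cW$ is determined on $I\otimes\cZ_0$. So we may identify $T(R)$ with $T(R_0)$.

The other embedding in (F4) makes $\cZ_0$ a $\cW$-$\cZ_0$-correspondence. Put
\[E_1:=(E_0\otimes\cZ_0)\otimes_{R_0\otimes\cZ_0}R,\]
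and restrict the injective left action of $R_0\otimes\cW$ to $R$. The ideal $I\otimes\cW$ is essential, so every nonzero ideal of $R$ contains $e_v\otimes\cW$ for some $v$. As $e_vE_0$ is full, $E_1$ is minimal. If $E_1^\ast\tau\leq\tau$, then evaluation on $e_v\otimes\cW$ shows that $e_vE_0$ has finite rank at $\tau$. By Step 2, $\tau=\tau_x$ for some $x\in C$. Conversely $E_1^\ast\tau_x=\tau_x/2$ by \eqref{eq:E0}.

Let $A_1\supset R$ be given by Proposition \ref{Prop:Toeplitz}. Its traces are exactly the extensions of the $\tau_x$. The map $\tau_x\mapsto x$ is a continuous equivariant linear bijection $T(A_1)\to C$. It is a homeomorphism because the cones have compact bases.

The algebra $D\subset R_0$ acts equivariantly on $R$, and hence on $A_1$, by multipliers. Put
\[A:=\IK(Y\otimes_DA_1)\otimes\cZ_0.\]
As in the proof of (3), $A$ realizes $(C,\Sigma)$. It is simple, separable, nuclear, $\cZ$-stable, amenable, and $\KK^\Gamma$-equivalent to $B$. Every trace on $A$ extends to $\IK(Y\otimes_DA_1)\otimes\cW$, whose $K_0$-group is zero. So the traces vanish on $K_0(A)$.
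\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:lift}]
Necessity follows from Theorem \ref{Thm:range}. For sufficiency, let $\Gamma$ be the acting group. We first find a separable nuclear amenable $\Gamma$-\Cs-algebra $P$ which is KK-equivalent to $\IC$ when the action is forgotten.

Consider the objects of $\KK^\Gamma$ that are isomorphic to nuclear amenable algebras. This class is closed under suspensions and countable direct sums. It is also closed under mapping cones. Indeed, after replacing the two algebras by equivariantly Morita equivalent ones, every odd $\KK^\Gamma$-class is the class of an equivariantly semisplit extension \cite{Tho}, and (F1) applies. So the class contains the localizing subcategory generated by $c_0(\Gamma)$. By Brown representability (\cite{MN}, Section 6), this subcategory contains an object $P$ with a morphism $P\to\IC$ that induces an isomorphism on $\KK_\ast^\Gamma(c_0(\Gamma),\,\cdot\,)=K_\ast(\,\cdot\,)$. All objects of the subcategory satisfy the UCT, so $P$ is as required.

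Apply Theorem \ref{Thm:range} (4) to the given action on $(T(A),\|\cdot\|)$ and to $B:=P\otimes A$, where $\Gamma$ acts trivially on $A$. The resulting algebra satisfies the UCT and has the same K-theory as $A$. By (F3), the identification of its traces with $T(A)$ is induced by an isomorphism with $A$. We transport the action along this isomorphism.
\end{proof}

\begin{Rem}\label{Rem:final}
We end with two limits on Theorem \ref{Thm:universal} and one more example.

\vspace{5pt}\noindent
(1): Suppose that a countable group $\Gamma$ acts amenably on a simple separable \Cs-algebra $A$ with $C:=T(A)\neq0$, and that $\Sigma:=\|\cdot\|$ is finite on $C$. Then $\Gamma$ is exact. Indeed, $x\mapsto\Sigma(x)^{-1}\Sigma\,d\mu_x$ is an equivariant Borel map from the compact space of all rays of $C$ to $\Prob(\partial C)$. By integrating the maps $m$ in \eqref{eq:Reiter}, we see that the action on this compact space is amenable for every quasi-invariant measure. It is then topologically amenable (\cite{ADR}, Theorem 3.3.7), so $\Gamma$ is exact (\cite{BO}, Theorem 5.1.7). Since non-exact countable groups exist, $\cA$ cannot be chosen with all traces bounded.

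\vspace{5pt}\noindent
(2): A connected group acts trivially on the $K_0$-group of an AF-algebra, and hence on its traces. If it acts amenably on a simple AF-algebra, it therefore acts amenably on the factor generated by an extreme trace. So it is amenable \cite{AD79}.

\vspace{5pt}\noindent
(3): The extreme traces of $\cA$ are dense, but few extreme traces already suffice for an amenable action. Every countable group $\Gamma$ acts amenably on a simple AF-algebra whose extreme traces are bounded and, up to scalars, are permuted simply transitively. To see this, take $\rho$ and $\eta$ as in \eqref{eq:eta} with $\Lambda=\Gamma$. As in the proof of Theorem \ref{Thm:universal}, there is a minimal correspondence $E$ over $c_0(\Gamma)\otimes\cQ$ with $E^\ast h=h\ast\eta$. If $h\ast\eta\leq h$, then $h\ast\eta^{\ast n}\leq3^{1-n}h\to0$. So $h=\sigma\ast(\delta_e+\rho)$ for a unique $\sigma\geq0$, namely $\sigma=h-h\ast\eta$. The algebra given by Proposition \ref{Prop:Toeplitz} is AF by (F2), and its extreme traces are the multiples of the left translates of $\delta_e+\rho\in\ell^1(\Gamma)$.
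\end{Rem}

\end{document}
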